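\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\Hf}{\mathbf{H}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\curl}{\nabla\times}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\numberwithin{equation}{section}

\begin{document}

\title[No collapse for the curl-curl problem]{Semiclassical states of the Kerr--Maxwell equations do not collapse at any power}
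\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the curl-curl problem with the focusing Kerr nonlinearity
$$
\eps^2\,\curl(\curl\U)+(V(x)-i\eps\sigma(x))\U=|\U|^2\U+\eps^2\J
$$
in a three-dimensional dielectric, $V<0$, without symmetry or smallness assumptions. We prove that the amplitude of every solution is bounded by a polynomial in its power, uniformly in the wavelength $\eps$. Thus the Maxwell equations arrest the collapse predicted by the nonlinear Schr\"odinger approximation. In a weakly absorbing medium solutions exist for arbitrarily large sources. As $\eps\to0^+$ they concentrate on a $1$-rectifiable set, whose length, for constant $V$, is at most proportional to the power.
\end{abstract}

\maketitle

\section{Introduction}

In a nonmagnetic medium with conductivity $\sigma\ge0$, driven by a current $\mathcal J$, the electric field $\mathcal E$, the magnetic field $\mathcal H$ and the displacement $\mathcal D$ obey the {\em Maxwell equations}
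$$
\curl\mathcal H=\partial_t\mathcal D+\sigma\mathcal E+\mathcal J,\qquad \partial_t\mathcal H+\curl\mathcal E=0 .
$$
We close the system with the {\em Kerr law} $\mathcal D=(-V(x)+2\langle|\mathcal E|^2\rangle)\mathcal E$, where $-V$ is the permittivity and $\langle\cdot\rangle$ is the average over one period. For $\mathcal E=\Re(\U e^{-it/\eps})$ and $\mathcal J=\Re(-i\eps\J e^{-it/\eps})$ we obtain the {\em curl-curl problem}
\begin{equation}\label{eq:main}
\eps^2\,\curl(\curl\U)+(V(x)-i\eps\sigma(x))\U=|\U|^2\U+\eps^2\J,\qquad \U:\R^3\to\C^3 .
\end{equation}

In optics \eqref{eq:main} is usually replaced by its paraxial approximation. If $V=-1$, $\sigma=0$ and $\J=0$, the ansatz $\U\approx\sqrt\eps\,\psi(x_1/\sqrt\eps,x_2/\sqrt\eps,x_3)e^{ix_3/\eps}e_1$ leads to
\begin{equation}\label{eq:nls}
2i\partial_3\psi+(\partial_1^2+\partial_2^2)\psi+|\psi|^2\psi=0 .
\end{equation}
Solutions of \eqref{eq:nls} may blow up once the power $\int_{\R^2}|\psi|^2$ reaches a critical value \cite{Kelley,Glassey,Weinstein}. It is an old question whether this {\em collapse} is an artefact of the approximation, see \cite{AAS} and the discussion in \cite{BFT}. Simulations and formal asymptotics, mostly for the scalar nonlinear Helmholtz equation, suggest that the focusing stops at the scale of the wavelength \cite{FF,Fibich,BFT}.

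The rigorous theory has gone in other directions. Variational methods give special solutions of curl-curl problems without sources \cite{BM,BDPR,Med}, and weak solutions of Helmholtz systems with a variational structure \cite{Sever}. For the focusing Kerr nonlinearity, the results of \cite{Gut,Mandel,AZ,WZ} on prescribed incident waves or sources require small data. Chen, Ev\'equoz and Weth \cite{CEW} treat large data for linearly bounded, and for certain defocusing, scalar nonlinearities. The limit $\eps\to0^+$ in the curl-curl problem was studied by Bieganowski, Konysz and Mederski \cite{BKM}, whose paper is our starting point. For cylindrically symmetric $V>0$ they reduce the problem to a scalar equation and find semiclassical states concentrating at points.

We treat the full system in an ordinary dielectric, and assume that for some $\Lambda\geq1$
\begin{enumerate}
\item[(V)] $V$ and $\sigma$ are Lipschitz, $\Lambda^{-1}\le -V\le\Lambda$, $0\le\sigma\le\Lambda$ and $|\nabla V|+|\nabla\sigma|\le\Lambda$.
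\end{enumerate}
Throughout, $0<\eps\le\Lambda^{-2}$ and $B_r:=B(0,r)$. Solutions belong to $H^1_{\rm loc}$ and satisfy the equation in the sense of distributions. Unless stated otherwise, the constants $C$, $\kappa$ and those hidden in $\lesssim$ depend only on $\Lambda$, and they may change from line to line. Put
$$
e_\eps(\U):=|\U|^2+|\U|^4+|\eps\curl\U|^2,\qquad \|\J\|_{H^2_\eps}^2:=\sum_{|\beta|\le2}\|(\eps\partial)^\beta\J\|_{L^2}^2 .
$$
The {\em power} of a solution in $B_2$ is
$$
\cP:=\eps^{-2}\int_{B_2}e_\eps(\U)\,dx+\|\J\|^2_{H^2_\eps(B_2)} .
$$
For the paraxial beam above, $\cP$ is comparable to $\int_{\R^2}|\psi|^2$. Our main result is the following.

\begin{Th}\label{thm:1}
Suppose that (V) holds. Every solution $\U$ of \eqref{eq:main} in $B_2$ satisfies
$$
\|\U\|^2_{L^\infty(B_1)}+\|\eps\curl\U\|^2_{L^\infty(B_1)}+\sup_{B(x,r)\subset B_1}\frac1{\eps^2r}\int_{B(x,r)}e_\eps(\U)\;\le\;C\,\cP(1+\cP)^\kappa ,
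$$
where $C$ and $\kappa$ depend only on $\Lambda$.
\end{Th}

The lossless case $\sigma=0$ is included. For linear waves, $|\U|^2\lesssim\cP$ is the classical diffraction limit: light cannot be focused into a spot much smaller than the wavelength. Theorem \ref{thm:1} says that this limit survives self-focusing at any power, up to a polynomial factor. Local elliptic regularity alone gives only a bound by a negative power of $\eps$.

\begin{Th}\label{thm:2}
Suppose that (V) holds and $\sigma\ge\Lambda^{-1}$. For every $\J\in H^2(\R^3;\C^3)$, problem \eqref{eq:main} has a solution $\U\in H^1(\R^3;\C^3)$. With $P:=\|\J\|_{H^2_\eps(\R^3)}^2$, all such solutions satisfy
$$
\eps^{-2}\int_{\R^3}e_\eps(\U)\,dx\lesssim P(1+P)^2,\qquad \|\U\|_{L^\infty(\R^3)}^2\lesssim P(1+P)^\kappa .
$$
\end{Th}

To describe the limit $\eps\to0^+$ we use the {\em Maxwell stress tensor}. With $n=-V$ and $\Hf=\eps\curl\U$, it is
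\begin{equation}\label{eq:T0}
T_0(\U):=\Big(\tfrac12|\Hf|^2+\tfrac n2|\U|^2+\tfrac14|\U|^4\Big)\Id-\Re(\Hf\otimes\overline\Hf)-(n+|\U|^2)\Re(\U\otimes\overline\U).
\end{equation}

\begin{Th}\label{thm:3}
Suppose that (V) holds, $\eps_k\to0^+$, and $\U_k$ solves \eqref{eq:main} in $B_2$ with $\eps=\eps_k$, $\J=\J_k$ and power at most $\cP$. Along a subsequence,
$\eps_k^{-2}e_{\eps_k}(\U_k)\rightharpoonup\mu$ and $\eps_k^{-2}T_0(\U_k)\rightharpoonup\cT$ as measures on $B_1$, and the following holds for
$$
A(x):=\lim_{r\to0}\limsup_{k\to\infty}\|\U_k\|_{L^\infty(B(x,r))},\qquad\Sigma:=\{x\in B_1:A(x)>0\}.
$$
\begin{itemize}
\item[(a)] $\cT$ is positive semidefinite and $\mu\lesssim\tr\cT\lesssim\mu$. Moreover $\div\cT$ is a finite measure, which vanishes on every open set where $V$ is constant, $\sigma=0$ and $\J_k=0$.
\item[(b)] $\Sigma$ is countably $1$-rectifiable, and $\mathcal H^1(\{A\ge\lambda\})\le C(\Lambda,\cP)\lambda^{-2}$ for $\lambda>0$.
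\item[(c)] Let $V$ be constant. There is $\theta_0=\theta_0(\Lambda)>0$ such that $\liminf_{r\to0}\mu(B(x,r))/r\ge\theta_0$ for all but countably many $x\in\Sigma$. In particular $\mathcal H^1(\Sigma)\lesssim\cP$.
\end{itemize}
\end{Th}

Here $\mathcal H^1$ is the Hausdorff measure. Part (c) says that, apart from point foci, light concentrates on filaments, each of which carries a definite amount of power.

Filaments do occur. Let $V=-1$, $\sigma=0$, $\J=0$, and let $u$ be a nontrivial decaying solution of $-u''-u'/r+u/r^2+u=u^3$ with $u(0)=0$, see \cite{IW}. In cylindrical coordinates, $\U=u(r/\eps)e^{i\sqrt2x_3/\eps}e_\theta$ solves \eqref{eq:main}. Its power and amplitude are of order one, and $\Sigma$ is the axis. So Theorem \ref{thm:1} is sharp with respect to $\eps$. We do not determine the best $\kappa$, and we do not claim uniqueness in Theorem \ref{thm:2}.

Let us explain the proof of Theorem \ref{thm:1}. If a divergence-free tensor $T$ is positive semidefinite, then $r^{-1}\int_{B_r}\tr T$ is nondecreasing, and a bound at the macroscopic scale passes down to the wavelength. For the Kerr stress tensor only the trace is positive on average. The transverse part of the trace corresponds to the Hamiltonian of \eqref{eq:nls}, which can be negative. We show that positivity is recovered by averaging. Tension can occur only where the field is large, and this set is thin. On a thin set, a suitable test field trades part of the tension for the positive trace. Each passage to a much larger scale therefore reduces the tension by a fixed factor, and the losses in the monotonicity formula are summable.

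The test fields come from the planar covering lemma and the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}. That a differential constraint restricts concentrations is the theme of \cite{DR,GR}, although we do not use those results. The passage from Theorem \ref{thm:1} to Theorem \ref{thm:3} follows the scheme known from harmonic maps \cite{Lin}.

\section{Functional setting and local estimates}

We write $\U$ for $\U(\eps\,\cdot)$ and set $n:=-V(\eps\,\cdot)$, $s:=\eps\sigma(\eps\,\cdot)$, $\jj:=\eps^2\J(\eps\,\cdot)$ and $R:=1/\eps$. Then \eqref{eq:main} becomes
\begin{equation}\label{eq:resc}
\curl\Hf=(n+|\U|^2)\U+\I,\qquad\Hf:=\curl\U,\quad\I:=is\U+\jj .
\end{equation}
Here $\Lambda^{-1}\le n\le\Lambda$, $0\le s\le n$ and $s+|\nabla n|+|\nabla s|\lesssim1/R$. With $e:=e_1(\U)$,
$$
\cP=R^{-1}\int_{B_{2R}}e+R\|\jj\|^2_{H^2(B_{2R})}.
$$
Since $\U\in L^6_{\rm loc}$ and $\div\Hf=0$, we have $\Hf\in H^1_{\rm loc}$. The dot product on $\C^3$ is bilinear. We put
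$$
w:=|\U|^2,\qquad \varrho_0:=e+|\jj|^2+|\div\jj|^2 .
$$
The divergence of \eqref{eq:resc} reads
\begin{equation}\label{eq:div}
(n+is+w)\div\U+\U\cdot\nabla w+q=0,\qquad q:=\U\cdot\nabla(n+is)+\div\jj .
\end{equation}
It implies a condition of Cordes type, which compensates for the kernel of the curl.

\begin{Lem}\label{lem:cordes}
Almost everywhere, $|\div\U|\le\frac{\sqrt{15}}4|\nabla\U|+\Lambda|q|$.
\end{Lem}

\begin{proof}
This is clear where $\U=0$. Elsewhere let $t:=\div\U$, $\omega:=\U/|\U|$, $b=b_1+ib_2:=w/(n+is+w)$ and $z:=\Re(\bar tb\omega)\in\R^3$. Note that $0\le b_1\le1$ and $|b_2|\le1/4$. Multiplying \eqref{eq:div} by $\bar t/(n+is+w)$, taking the real part and adding $|t|^2$, we get
$$
2|t|^2\le\Re\sum_{k,l}(\bar t\delta_{kl}-2z_k\bar\omega_l)\,\partial_kU_l+\Lambda|t||q| .
$$
Write $\bar t\omega=z'+iz''$, so that $z=b_1z'-b_2z''$ and $|z'|^2+|z''|^2=|t|^2$. The squared Euclidean norm of the matrix in parentheses is $3|t|^2+4(|z|^2-z\cdot z')$, and
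$$
|z|^2-z\cdot z'=(b_1^2-b_1)|z'|^2+b_2(1-2b_1)z'\cdot z''+b_2^2|z''|^2\le\tfrac3{16}|t|^2 .
$$
The Cauchy--Schwarz inequality gives the claim.
\end{proof}

\begin{Lem}\label{lem:local}
Let $\U$ solve \eqref{eq:resc}.
\begin{itemize}
\item[(i)] For compactly supported Lipschitz $\vp$,
$$\int\vp^2|\nabla\U|^2\lesssim\int\vp^2(|\Hf|^2+|\U|^2+|\div\jj|^2)+|\nabla\vp|^2|\U|^2 .$$
\item[(ii)] If $r'<r$ and $\int_{B(x,r)}\varrho_0\le\delta^2$, then $\|\U\|_{H^1(B(x,r'))}\lesssim\delta$ and $\|\Hf\|_{H^1(B(x,r'))}\lesssim\delta+\delta^3$, with constants depending also on $r,r'$.
\item[(iii)] If $\delta^2=\int_{B(x,1)}e+\|\jj\|^2_{H^2(B(x,1))}$, then $|\U|+|\Hf|\lesssim\delta(1+\delta)^\kappa$ in $B(x,1/4)$.
\end{itemize}
\end{Lem}

\begin{proof}
For $\delta,k>0$ and $p\ge0$ let $y:=(\delta^2+w)^{1/2}$ and $\zeta=\zeta(w):=\min\{y,k\}^{2p}$. Then $0\le w\zeta'\le p\zeta$. Insert $\Phi=\vp^2\zeta\overline\U\in H^1$ in the identity $\int\nabla\U:\nabla\Phi=\int\Hf\cdot\curl\Phi+\div\U\div\Phi$ and take the real part. By \eqref{eq:div}, $\Re(\div\U\;\overline\U\cdot\nabla w)\le\Lambda|q||\U||\nabla w|$. Hence
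\begin{multline*}
\int\vp^2\Big(\zeta|\nabla\U|^2+\tfrac12\zeta'|\nabla w|^2\Big)\le\int\vp^2\zeta(|\Hf|^2+|\div\U|^2)\\
+C\int\vp^2\zeta'(|\Hf|+|q|)|\U||\nabla w|+\zeta|\vp||\nabla\vp||\U||\nabla\U| .
\end{multline*}
Lemma \ref{lem:cordes} and Young's inequality yield
\begin{equation}\label{eq:moser}
\int\vp^2\zeta|\nabla\U|^2\lesssim(1+p)\int\vp^2\zeta(|\Hf|^2+|q|^2)+\int\zeta|\U|^2|\nabla\vp|^2 .
\end{equation}
For $p=0$ this is (i). Part (ii) follows from (i), the embedding $H^1\subset L^6$, and the div-curl estimate for $\Hf$.

For (iii) let $\beta:=1+\delta^{-2}(|\Hf|^2+|\div\jj|^2)$, so that $|\Hf|^2+|q|^2\lesssim\beta y^2$. On $B(x,3/4)$, part (ii) gives $\|\beta\|_{L^3}\lesssim1+\delta^4$ and $\|y\|_{L^3}\lesssim\delta$. Apply the Sobolev inequality to $\vp y\zeta^{1/2}$, where $0\le\vp\le1$ is supported in this ball. Using \eqref{eq:moser} and letting $k\to\infty$, we find
$$
\|\vp y^{1+p}\|_{L^6}^2\lesssim(1+p)^3\big(1+\delta^4+\|\nabla\vp\|_{L^\infty}^2\big)\|y^{1+p}\|^2_{L^3(\operatorname{supp}\vp)} .
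$$
Moser's iteration with $1+p=1,2,4,\dots$ gives $y\lesssim\delta(1+\delta)^\kappa$ in $B(x,1/2)$. Then \eqref{eq:resc} bounds $\curl\Hf$ there, and hence bounds $\Hf$ in $W^{1,6}(B(x,1/4))\subset L^\infty$.
\end{proof}

\section{The stress tensor}

Let $T_0$ be given by \eqref{eq:T0}, and put
$$
g_0:=|\I|(|\U|+|\nabla\U|)+|\jj|^2+|\div\jj|^2+|\nabla n|\,e .
$$
Inequalities between symmetric matrices are meant in the sense of quadratic forms. For $G=(G_{klm})$ symmetric in $k,l$, we write $(\div G)_{kl}=\sum_m\partial_mG_{klm}$.

\begin{Lem}\label{lem:stress}
Every solution of \eqref{eq:resc} satisfies
\begin{align}
\div\Re(\overline\U\times\Hf)&=|\Hf|^2-n|\U|^2-|\U|^4-\Re\,\overline\I\cdot\U,\label{eq:nehari}\\
\tr T_0-\tfrac38\div\Re(\overline\U\times\Hf)&=\tfrac18(|\Hf|^2+7n|\U|^2+|\U|^4)+\tfrac38\Re\,\overline\I\cdot\U,\label{eq:trace}\\
(\div T_0)_k&=\tfrac12|\U|^2\partial_kn-\Re\,\overline\I\cdot\partial_k\U+\div\Re(U_k\overline\I).\label{eq:force}
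\end{align}
Moreover there is $G_0$ with $|G_0|\lesssim|\Hf|(|\U|+|\nabla\Hf|)$ such that
\begin{equation}\label{eq:pos}
T_0+\div G_0\ge-C(|\U|^4+|\U|^6+g_0)\Id .
\end{equation}
\end{Lem}

\begin{proof}
Multiplying \eqref{eq:resc} by $\overline\U$ gives \eqref{eq:nehari}. Since $\tr T_0=\frac12|\Hf|^2+\frac n2|\U|^2-\frac14|\U|^4$, we get \eqref{eq:trace}.

The terms of $T_0$ containing $\Hf$ have divergence $\Re(\overline\Hf\times\curl\Hf)$. In the others substitute $(n+w)\U=\curl\Hf-\I$. Their divergence is $\Re((\curl\overline\Hf)\times\Hf)$ plus the right-hand side of \eqref{eq:force}. The two cross products cancel.

For \eqref{eq:pos} fix a unit vector $a\in\R^3$, and let $Z:=\U\times a$ and $\N:=w\U+\I$. Then
$$
\div Z=a\cdot\Hf,\qquad nZ=\partial_a\Hf-\nabla(a\cdot\Hf)-\N\times a .
$$
These identities, \eqref{eq:nehari} and $\div\Hf=0$ give
\begin{align*}
a\cdot T_0a&=n|Z|^2-|a\cdot\Hf|^2+\tfrac12\div\Re(\overline\U\times\Hf)+O(|\U|^4+|\I||\U|),\\
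n|Z|^2-|a\cdot\Hf|^2&=\Re\,\partial_a\overline\Hf\cdot Z-\div\Re((a\cdot\overline\Hf)Z)+O(|\N||\U|),\\
n\Re\,\partial_a\overline\Hf\cdot Z&=|\partial_a\Hf|^2-\div\Re((a\cdot\Hf)\partial_a\overline\Hf)+O(|\N||\partial_a\Hf|).
\end{align*}
Define $G_0$ by the vector-valued quadratic form
$$
G_0(a,a):=\Re\Big(-\tfrac12|a|^2\,\overline\U\times\Hf+(a\cdot\overline\Hf)\,\U\times a+n^{-1}(a\cdot\Hf)\partial_a\overline\Hf\Big).
$$
The errors $|\N||\partial_a\Hf|$ and $|\nabla n||\Hf||\partial_a\Hf|$ are absorbed by $|\partial_a\Hf|^2/n$ at the cost of $C(|\N|^2+|\nabla n|^2|\Hf|^2)$. As $|\I|^2\lesssim|\I||\U|+|\jj|^2$, we obtain \eqref{eq:pos}.
\end{proof}

We now isolate the properties that will be used. Let $T\in L^1(\R^3)$ be a field of symmetric matrices and let $0\le\varrho,g\in L^1(\R^3)$. Put
$$
h:=1_{B_5}*g,\qquad m(x):=\min\Big\{1,\int_{B(x,1)}\varrho\Big\}.
$$
We call $(T,\varrho,g)$ {\em admissible} with constant $C_0\geq1$ if there are $Y$ and $G$ such that, in the sense of distributions,
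\begin{enumerate}
\item[(T1)] $|T|+|Y|+|G|\le C_0\varrho$;
\item[(T2)] $|\div T|\le h$;
\item[(T3)] $\tr T+\div Y\ge\varrho/C_0-h$;
\item[(T4)] $T+\div G\ge-(C_0m\varrho+h)\Id$.
\end{enumerate}
Fix a radial mollifier $\eta\ge0$ supported in $B_1$.

\begin{Lem}\label{lem:adm}
Let $\U$ solve \eqref{eq:resc} in $B_{2R}$, $R\ge100$. There is an admissible triple with $C_0=C_0(\Lambda)$ and $\int g\lesssim\cP$ such that $T=\eta*T_0$, $\varrho=1_{B_5}*\varrho_0$ and $g=Cg_0$ in $B_{R+1}$.
\end{Lem}

\begin{proof}
We first verify (T1)--(T4) in $B_{2R-10}$ for the functions given by these formulas. Clearly $|T|\lesssim\varrho$. Condition (T2) follows from \eqref{eq:force}, since the last derivative there can be put on $\eta$.

The radial function $|B_5|\eta-1_{B_5}$ has mean zero, so it equals $\div\Gamma$ with $|\Gamma|\lesssim1_{B_5}$. Hence $|B_5|\,\eta*\varrho_0=\varrho+\div(\Gamma*\varrho_0)$. Convolving \eqref{eq:trace} with $\eta$, we get (T3) with $|Y|\lesssim\varrho$.

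Let $\varrho_1:=\psi*\varrho_0$, where $\psi$ is smooth and $1_{B_3}\le\psi\le1_{B_4}$. Then $\varrho_1+|\nabla\varrho_1|\lesssim\varrho$ and $\min\{1,\varrho_1\}\le m$. Set $\chi:=\min\{1,(2-\varrho_1)_+\}$ and $G:=\chi\,\eta*G_0$. Where $\varrho_1\le2$, Lemma \ref{lem:local}(ii) gives
$$
\eta*|G_0|\lesssim\varrho_1,\qquad\eta*(|\U|^4+|\U|^6)\lesssim\varrho_1^2\lesssim m\varrho .
$$
Thus $|G|\lesssim\varrho$. Moreover
$$
T+\div G=\chi\,\eta*(T_0+\div G_0)+(1-\chi)T+(\eta*G_0)\nabla\chi .
$$
The last two terms are $O(\varrho)$ and vanish unless $m=1$. So (T4) follows from \eqref{eq:pos}.

Choose $r\in[3R/2,7R/4]$ such that the shell $S:=\{||x|-r|<8\}$ satisfies $\int_S\varrho_0\lesssim\cP$. Multiply $T,Y,G$ by $\min\{1,(r+1-|x|)_+\}$, and $\varrho$ by $1_{B_{r+1}}$. Nothing changes in $B_r$, and the new errors in $B_{r+1}\setminus B_r$ are $O(1_{B_5}*(\varrho_01_S))$. So we obtain an admissible triple with $g:=C(g_01_{B_{r+2}}+\varrho_01_S)$. Finally, $g_0\lesssim R^{-1}(e+|\nabla\U|^2)+R(|\jj|^2+|\div\jj|^2)$, and Lemma \ref{lem:local}(i) gives $\int g\lesssim\cP$.
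\end{proof}

\section{Recovery of positivity at large scales}

In this section constants depend only on $C_0$, unless they carry a subscript $\alpha$.

\begin{Th}\label{thm:abs}
Let $(T,\varrho,g)$ be admissible and $\int g\le\Theta$.
\begin{itemize}
\item[(a)] $\int_{B(x,r)}\varrho\lesssim\Theta(1+\Theta)^\kappa r$ for all $x\in\R^3$ and $r\ge1$.
\item[(b)] If $0\le\vp\in C_0^\infty(B_1)$, then, as $L\to\infty$,
$$
\frac1L\int\vp(x/L)\,T\,dx\ge-\Big(C\|\vp\|_{L^\infty}\int_{B_{3L}}g+o(1)\Big)\Id,
$$
where $o(1)$ depends only on $\vp$, $C_0$ and $\Theta$.
\end{itemize}
\end{Th}

We begin by removing the defect $g$. Let $\tilde h:=\tilde\psi*g$, where $\tilde\psi$ is smooth and $1_{B_5}\le\tilde\psi\le1_{B_6}$. Then $f:=\div(T+\tilde h\Id)$ satisfies $|f|\lesssim1_{B_6}*g$. For each $y\neq0$ there is an orthonormal basis such that the three lines through $y$ in its directions avoid $B_{|y|/2}$: take vectors making nearly equal angles with $y$. By compactness, finitely many bases suffice. Hence $f=\sum_af_aa$, a finite sum over unit vectors $a$, where $0\le f_a\le|f|$ and the line $y+\R a$ avoids $B_{|y|/2}$ whenever $f_a(y)\ne0$. Put
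$$
T'(x):=\sum_aa\otimes a\int_0^\infty f_a(x+ta)\,dt .
$$
This tensor carries the force $f$ to infinity along rays. We have $T'\ge0$, $\div T'=-f$, and
\begin{equation}\label{eq:rays}
\int_{B(x,r)}\tr T'\lesssim\Theta r,\qquad\int_{B_L}(\tilde h+\tr T')\lesssim L\int_{B_{3L}}g\quad(L\ge6).
\end{equation}
The pair $T+\tilde h\Id+T'$, $\varrho+\tilde h+\tr T'$ satisfies (T1)--(T4) with $h=0$ and a larger $C_0$. By \eqref{eq:rays}, it suffices to prove (a), and (b) without the term containing $g$, for this pair. We denote it again by $T,\varrho$, and define $m$ accordingly.

From now on, therefore, $\div T=0$, $|T|\lesssim\varrho$, and
\begin{equation}\label{eq:growth}
\int_{B(x,r)}\varrho\le M_0+C\Theta r
\end{equation}
for all $x,r$, with a finite $M_0$ that will not enter the estimates. For compactly supported Lipschitz functions $\vp\ge0$ and matrix fields $M\ge0$, conditions (T3) and (T4) give
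\begin{align}
\int\vp\varrho&\le C_0\int\vp\tr T+C\int|\nabla\vp|\varrho,\label{eq:w3}\\
\int M:T&\ge-C\int(m|M|+|\nabla M|)\varrho .\label{eq:w4}
\end{align}

The first lemma shows that the set where $m$ is not small is almost one-dimensional.

\begin{Lem}\label{lem:lower}
For every $\alpha\in(0,1)$ there is $c_\alpha>0$ such that $\int_{B(x,\ell)}\varrho\ge c_\alpha m(x)\ell^{1-\alpha}$ for all $x\in\R^3$ and $\ell\ge1$.
\end{Lem}

\begin{proof}
Take $x=0$ and let $E(r):=\int_{B_r}\varrho$. We claim that for $0<\theta<1/8$, with $C$ independent of $\theta$,
\begin{equation}\label{eq:step}
L\ge\theta^{-3},\quad E(L)\le\theta^4L\qquad\Longrightarrow\qquad E(\theta L)\le C\theta E(L).
\end{equation}
Let $Z$ be the set of $r\le L/2$ such that $m>\theta$ somewhere on $\partial B_r$. A $2$-separated subset of $Z$ has at most $E(L)/\theta\le\theta^3L$ points. Hence
$$
\xi(r):=\min\big\{1,\ \theta\operatorname{dist}\big(r,\,Z\cup[0,\theta L]\cup[L/2,\infty)\big)\big\}
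$$
equals $1$ on $[\theta L,L/2]$ outside a set of measure $O(\theta^2L)$. With $r_*:=\max\{r,\theta L\}$, it follows that $F(r):=\int_r^\infty\xi(t)t^{-2}dt=1/r_*+O(1/L)$. Testing $\div T=0$ with $F(r)x$, where $r=|x|$, gives
$$
\int\Big(F-\frac\xi r\Big)\tr T=-\int M:T,\qquad M:=\frac\xi r\Big(\Id-\frac{x\otimes x}{r^2}\Big)\ge0 .
$$
Since $m\le\theta$ where $\xi>0$, we have $m|M|+|\nabla M|\lesssim1/L$. By \eqref{eq:w4}, the right-hand side is at most $CE(L)/L$. In $B_L$,
$$
F-\xi/r=\vp+O(1/L),\qquad\vp:=(1-\xi)(1/r_*-1/L)_+ .
$$
Here $|\nabla\vp|\lesssim1/L$, and $\vp\ge1/(2\theta L)$ in $B_{\theta L}$. So \eqref{eq:w3} proves \eqref{eq:step}.

Fix $\theta$ with $C\theta\le\theta^{1-\alpha}$. If $E(\ell)>\theta^4\ell^{1-\alpha}$, we are done. Otherwise \eqref{eq:step} applies successively to $L=\ell,\theta\ell,\dots$, because $E(L)/L^{1-\alpha}$ does not increase along this sequence. We reach $r\in[1,\theta^{-3})$ with $m(0)\le E(r)\le\theta^{-3}E(\ell)/\ell^{1-\alpha}$.
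\end{proof}

The next lemma is a discrete form of a construction from \cite{ACP}. We include the proof.

\begin{Lem}\label{lem:width}
Let $F\subset\R^2$ have at most $N$ points. There are Lipschitz functions $w_1,w_2$ on $\R^2$ such that $|w_i|\le2\sqrt N$, $|\partial_kw_i|\le1$ and $\partial_iw_i\in\{0,1\}$ a.e., and $\partial_1w_1+\partial_2w_2\ge1$ a.e.\ in $F+[-1,1]^2$.
\end{Lem}

\begin{proof}
Order $F$ by $p\preceq p'$ if $p_1'-p_1\ge|p_2'-p_2|$. Remove chains with at least $\sqrt N$ elements as long as possible. The remainder splits into at most $\sqrt N$ antichains, by repeated removal of the minimal elements. Thus $F$ lies on at most $\sqrt N$ graphs $x_2=f_i(x_1)$ and at most $\sqrt N$ graphs over the other axis, all $1$-Lipschitz.

Rearranging values pointwise, we may assume $f_1\le f_2\le\dots$. Let $\tilde f_1:=f_1$ and $\tilde f_i:=\max\{f_i,\tilde f_{i-1}+4\}$. The strips $|x_2-\tilde f_i(x_1)|\le2$ have disjoint interiors and cover the strips $|x_2-f_i(x_1)|\le2$. Let $w_2$ be the sum of the truncations of $x_2-\tilde f_i(x_1)$ to $[-2,2]$. Define $w_1$ in the same way from the other graphs.
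\end{proof}

Let $P_\ell(x):=\pi^{-2}\ell(\ell^2+|x|^2)^{-2}$ be the Poisson kernel. Recall that $P_\ell*P_t=P_{\ell+t}$ and $|\nabla P_\ell|+|\partial_\ell P_\ell|\lesssim P_\ell/\ell$. Set
$$
T_\ell:=P_\ell*T,\qquad u_\ell:=\tr T_\ell,\qquad D(L):=\sup_{\ell\ge L}\sup_x\ell^2u_\ell(x).
$$
By \eqref{eq:growth}, we may use translates of $P_\ell$ in \eqref{eq:w3} and \eqref{eq:w4}. So there are constants $\ell_*,\nu_0\ge1$ such that for $\ell\ge\ell_*$
\begin{equation}\label{eq:comp}
P_\ell*\varrho\lesssim u_\ell\lesssim P_\ell*\varrho,\qquad|T_\ell|\le\nu_0u_\ell,\qquad|\partial_\ell u_\ell|\lesssim u_\ell/\ell .
\end{equation}
In particular $D$ is finite, continuous and nonincreasing on $[\ell_*,\infty)$, and $D(\infty)\lesssim\Theta$.

\begin{Lem}\label{lem:mono}
If $\ell\ge\ell_*$, $\nu\geq0$ and $T_\ell\ge-\nu u_\ell\Id$ in $\R^3$, then $t\mapsto t^{2+8\nu}u_{\ell+t}(x)$ is nondecreasing for every $x$.
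\end{Lem}

\begin{proof}
Take $x=0$ and write $tP_t=\psi(r)$. Then $\partial_t(t^2P_t)=-\psi-r\psi'$ and $0\le-r\psi'\le4\psi$. Testing $\div T_\ell=0$ with $\psi x$, we obtain
$$
\partial_t\big(t^2u_{\ell+t}(0)\big)=\int(-r\psi')\Big(\Id-\frac{x\otimes x}{r^2}\Big):T_\ell\ge-8\nu\,t\,u_{\ell+t}(0).\qedhere
$$
\end{proof}

The following lemma is the key step.

\begin{Lem}\label{lem:key}
There is $\gamma\in(1/2,1)$ such that for every $\alpha\in(0,1)$ there is $K_\alpha$ with the following property. If $0<\nu\le\nu_0$,
$$
\ell\ge K_\alpha\nu^{-6},\qquad L\ge K_\alpha\nu^{-6}\ell^{1+\alpha}(1+D(L)),
$$
and $T_\ell\ge-\nu u_\ell\Id$ in $\R^3$, then $T_L\ge-\gamma\nu u_L\Id$ in $\R^3$.
\end{Lem}

\begin{proof}
The assumptions are invariant under rigid motions, so it suffices to estimate $(T_L)_{11}(0)$. Let $\tau>0$ be a small constant, to be fixed independently of $\alpha$. The constants $C$ below do not depend on $\tau$. Put
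$$
\lambda:=\tau^2\nu,\qquad d:=\ell/\lambda,\qquad Z:=\{m>\lambda\},\qquad Z_d:=Z+B_d .
$$
If $K_\alpha$ is large, then $\ell\ge\max\{\ell_*,1/\lambda\}$ and $2\ell\le d\le L$.

{\em Step 1. Outside $Z_d$ there is little tension.} We have $P_\ell\le4\lambda P_d$ outside $B_d$. Hence \eqref{eq:w4} and \eqref{eq:comp} give
\begin{equation}\label{eq:dark}
T_\ell\ge-Cq\,\Id\quad\text{in }\R^3\setminus Z_d,\qquad q:=\lambda(u_\ell+u_d).
\end{equation}

{\em Step 2. A test field.} Fix a ball $B=B(x_0,2L)$ and a maximal $2\ell$-separated subset $F$ of $Z\cap B(x_0,3L)$. Then $Z_d\cap B\subset F+B_{3d}$. Since $\int_{B(x_0,4L)}\varrho\lesssim LD(L)$, Lemma \ref{lem:lower} gives
$$
N:=\#F\lesssim\frac{LD(L)}{c_\alpha\lambda\ell^{1-\alpha}} .
$$
Let $d_1:=3d$ and $d_2:=3d\sqrt{\nu_0/\nu}$. Apply Lemma \ref{lem:width} to $\{(p_1/d_1,p_2/d_2):p\in F\}$, and set $W_i(x):=d_iw_i(x_1/d_1,x_2/d_2)$ for $i=1,2$. The same construction with $x_3$ in place of $x_2$ gives functions $W_1'$ and $W_3$ of $(x_1,x_3)$. Define
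$$
X:=\big(-(1+2\nu_0)(W_1+W_1'),\ \nu W_2,\ \nu W_3\big).
$$
Then $|X|^2\lesssim d_2^2N\lesssim L\ell^{1+\alpha}D(L)/(c_\alpha\lambda^3\nu)$. So for $K_\alpha$ large, depending on $\tau$ and $c_\alpha$,
\begin{equation}\label{eq:Xsmall}
|X|\le\lambda L .
\end{equation}
Let $a_1:=\partial_1(W_1+W_1')\in\{0,1,2\}$, and $a_i:=\partial_iW_i\in\{0,1\}$ for $i=2,3$. At almost every point of $Z_d\cap B$,
\begin{equation}\label{eq:alt}
a_1\ge1\qquad\text{or}\qquad a_2=a_3=1 .
\end{equation}

{\em Step 3. A pointwise gain.} Let $M:=e_1\otimes e_1+\frac\tau2(\nabla X+\nabla X^T)$. Its diagonal entries are $1-\tau(1+2\nu_0)a_1$, $\tau\nu a_2$ and $\tau\nu a_3$. Moreover $M_{23}=0$ and $|M_{12}|+|M_{13}|\lesssim\tau\sqrt\nu$. For small $\tau$ and any unit vector $v$,
$$
v\cdot Mv\ge\tau\nu a_2a_3+\tfrac14v_1^2-C\tau\sqrt\nu|v_1|\ge\tau\nu a_2a_3-C\lambda .
$$
The matrix $T_\ell+\nu u_\ell\Id$ is positive semidefinite, with trace $(1+3\nu)u_\ell$. Therefore
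\begin{align*}
M:T_\ell&\ge(\tau\nu a_2a_3-C\lambda)(1+3\nu)u_\ell-\nu u_\ell\tr M\\
&\ge-\nu u_\ell+\tau\nu u_\ell\big[(1+3\nu)a_2a_3+(1+2\nu_0)a_1-\nu(a_2+a_3)\big]-C\lambda u_\ell .
\end{align*}
In both cases of \eqref{eq:alt} the bracket is at least $1$. Outside $Z_d$ we argue in the same way with \eqref{eq:dark}, and get $M:T_\ell\ge-Cq$. Thus, almost everywhere in $B$,
\begin{equation}\label{eq:gain}
(T_\ell)_{11}+\tau\nabla X:T_\ell\ge-(1-\tau)\nu u_\ell-Cq .
\end{equation}

{\em Step 4. Integration.} Take a partition of unity $(\chi_i)$ with $|\nabla\chi_i|\lesssim1/L$, subordinate to balls of radius $2L$ with bounded overlap, and let $X_i$ be the corresponding fields. Multiply \eqref{eq:gain} by $\chi_iP_{L-\ell}$, integrate and sum. By $\div T_\ell=0$ and \eqref{eq:Xsmall},
$$
\sum_i\Big|\int\chi_iP_{L-\ell}\nabla X_i:T_\ell\Big|\le\lambda L\sum_i\int|\nabla(\chi_iP_{L-\ell})||T_\ell|\lesssim\lambda u_L(0).
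$$
Also $\int P_{L-\ell}\,q=\lambda(u_L+u_{L-\ell+d})(0)\lesssim\lambda u_L(0)$ by \eqref{eq:comp}. We conclude that
$$
(T_L)_{11}(0)\ge-(1-\tau+C\tau^2)\nu u_L(0).
$$
Fix $\tau$ with $C\tau\le1/2$ and put $\gamma:=1-\tau/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
Let $0<\alpha\le1-\gamma$, to be chosen below, and let $\nu_j:=\gamma^j\nu_0$. Take $K\ge\max\{3,\ell_*\}$, depending on $\alpha$, with $K^{j+1}\ge K_\alpha\nu_j^{-6}$ for all $j\geq0$. Let $\ell_0:=K$ and define $\ell_{j+1}>\ell_j$ by
$$
\ell_{j+1}=K^{j+1}\ell_j^{1+\alpha}(1+D(\ell_{j+1})).
$$
This is possible because $L/(1+D(L))$ is continuous and increases to infinity. By \eqref{eq:comp} and Lemma \ref{lem:key},
\begin{equation}\label{eq:nuj}
T_{\ell_j}\ge-\nu_ju_{\ell_j}\Id\qquad\text{for all }j\ge0 .
\end{equation}

Put $y_j:=\log(1+D(\ell_j))$, $t_j:=\log\ell_j$ and
$$
k_j:=t_{j+1}-t_j=(j+1)\log K+\alpha t_j+y_{j+1}\ge1 .
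$$
For $j\ge1$ and $\ell_j\le\ell\le\ell_{j+1}$, Lemma \ref{lem:mono} at the scale $\ell_{j-1}\le3^{-j}\ell$ gives
$$
\ell^2u_\ell\le(1-3^{-j})^{-2-8\nu_0}\exp(8\nu_{j-1}k_j)\,\ell_{j+1}^2u_{\ell_{j+1}} .
$$
For $j=0$ we use the last inequality in \eqref{eq:comp} instead. Hence, with $C$ independent of $\alpha$,
\begin{equation}\label{eq:Dj}
D(\ell_j)\le\exp(C\gamma^jk_j)\,D(\ell_{j+1})\qquad(j\ge0).
\end{equation}
In particular $y_j\le(1+C\gamma^j)y_{j+1}+C\gamma^j((j+1)\log K+\alpha t_j)$. Since $\prod_j(1+C\gamma^j)<\infty$ and $D(\infty)\lesssim\Theta$,
$$
y_0\le C\Big(\log(1+\Theta)+\log K+\alpha\sum_j\gamma^jt_j\Big).
$$
On the other hand $y_j\le y_0$, so that
\begin{equation}\label{eq:tj}
t_j\le(1+\alpha)^j\big(jy_0+(1+j^2)\log K\big).
\end{equation}
As $\gamma(1+\alpha)\le1-(1-\gamma)^2$, we get $\sum_j\gamma^jt_j\le C(y_0+\log K)$, again with $C$ independent of $\alpha$. We now fix $\alpha$ so small that the resulting term $C\alpha y_0$ can be absorbed. This also fixes $K$. It follows that
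$$
y_0+\sum_j\gamma^jk_j\lesssim1+\log(1+\Theta).
$$
Multiplying the inequalities \eqref{eq:Dj}, we obtain $D(\ell_0)\lesssim\Theta(1+\Theta)^\kappa$. Since $\int_{B(x,r)}\varrho\lesssim rD(r)$ for $r\ge\ell_0$, and $\ell_0$ is a constant, (a) follows.

For (b) let $\vp_L:=\vp(\cdot/L)$ and fix $j$. By \eqref{eq:tj}, $\ell_j$ is bounded in terms of $j$ and $\Theta$. Hence $|P_{\ell_j}*\vp_L-\vp_L|\le o(1)(1+|x|/L)^{-4}$ as $L\to\infty$. Also $\int(1+|x|/L)^{-4}\varrho\lesssim LD(\ell_0)$. Integrating \eqref{eq:nuj} against $\vp_L$, we get $L^{-1}\int\vp_LT\ge-(C(\vp,\Theta)\nu_j+o(1))\Id$. Since $j$ is arbitrary, (b) follows.
\end{proof}

\section{Uniform bounds and existence of semiclassical states}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We use the variables of \eqref{eq:resc}. If $R\ge100$, Lemma \ref{lem:adm} and Theorem \ref{thm:abs}(a) give
$$
\int_{B(x,r)}e\lesssim\int_{B(x,r)}\varrho\lesssim\cP(1+\cP)^\kappa r\qquad\text{for }r\ge1,\ B(x,r)\subset B_{R+1}.
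$$
If $R<100$, the resulting bound for $e$ is trivial. Taking $r=1$ and using Lemma \ref{lem:local}(iii), we obtain the $L^\infty$ bounds in $B_R$. These in turn cover the radii $r<1$.
\end{proof}

For the existence proof we need to control the energy by the $L^2$ norm, which is all that absorption provides.

\begin{Lem}\label{lem:mass}
Let $\U$ solve \eqref{eq:resc} in $B=B(x_0,2L)$, $L\ge1$. Put $M:=\int_B|\U|^2$, $E:=\int_Be$ and $g_1:=|\I|(|\U|+|\nabla\U|)+|\nabla n||\U|^2+|\div\jj|^2$. Then
$$
\int_{B(x_0,L)}e\lesssim M+\frac{M^2}{L^2}E+L\int_Bg_1 .
$$
\end{Lem}

\begin{proof}
Take $x_0=0$, let $\delta>0$ be a small constant, and put $N:=1+\lfloor3\delta^{-1}\int_B|\U|^3\rfloor$. Split $B_{2L}\setminus B_L$ into $N$ shells of width $d=L/N$. One of them, $S$, satisfies
$$
\int_S|\U|^3\le\delta,\qquad\int_S|\U|^2\le\frac{3M}N,\qquad\int_Sg_1\le\frac3N\int_Bg_1 .
$$
Let $S'$ be its middle third. Let $\vp$ be a cut-off supported in $S$, with $\vp=1$ on $S'$ and $|\nabla\vp|\lesssim1/d$. Put $Q:=\int_S(1+d^{-2})|\U|^2+g_1$. By \eqref{eq:nehari} and Lemma \ref{lem:local}(i),
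$$
\int\vp^2|\Hf|^2\lesssim\int\vp^2|\U|^4+Q,\qquad\int\vp^2|\U|^4\le\delta^{2/3}\|\vp\U\|_{L^6}^2\lesssim\delta^{2/3}\Big(\int\vp^2|\Hf|^2+Q\Big).
$$
Fixing $\delta$ small, we get $\int_{S'}e\lesssim Q$.

Let $\chi$ be a radial function which passes from $1$ to $0$ across $S'$, with $|\nabla\chi|\lesssim1/d$. Test \eqref{eq:force} with $\chi x$ and \eqref{eq:trace} with $\chi$. Since $(1+|x|)|\nabla\chi|\lesssim N$,
$$
\int\chi e\lesssim N\int_{S'}(e+g_1)+L\int_Bg_1\lesssim\Big(1+\frac{N^2}{L^2}\Big)M+L\int_Bg_1 .
$$
It remains to note that $N^2\lesssim1+ME$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
In the variables of \eqref{eq:resc} we have $\eps\lesssim s\lesssim\eps$ and $\|\jj\|_{H^2}^2=\eps P$.

{\em A priori bound.} Let $\U\in H^1(\R^3)$ be a solution, $M:=\int|\U|^2$ and $E:=\int e$. Testing with $\overline\U$ gives $\int s|\U|^2=-\Im\int\jj\cdot\overline\U$. Hence $M\lesssim P/\eps$ and $\|\I\|_{L^2}^2\lesssim\eps P$. By Lemma \ref{lem:local}(i), $\int g_1\lesssim(\eps PE)^{1/2}+P$. Summing Lemma \ref{lem:mass} over a covering with bounded overlap, we get
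$$
E\lesssim M+M^2L^{-2}E+L(\eps PE)^{1/2}+LP .
$$
Choose $L=C(1+P)/\eps$ with $C$ large. Then
\begin{equation}\label{eq:apriori}
\eps E\lesssim P(1+P)^2 .
\end{equation}
This is the first asserted estimate. The second follows from Theorem \ref{thm:1}, applied around every point.

{\em Periodic solutions.} Restrict $n$ and $s$ to a large cube centred at $0$, and extend them periodically by even reflections. Cut $\jj$ off inside the cube and extend it with the same period. On the resulting torus $\mathbb T$, the proof of \eqref{eq:apriori} applies without change once the period exceeds $4L$. Together with Lemma \ref{lem:local}(i), it bounds in $H^1(\mathbb T)$ all solutions with sources $t\jj$, $0\le t\le1$, uniformly in the period.

Let $\mathcal X$ be the real Banach space of divergence-free fields in $W^{1,4}(\mathbb T;\C^3)$. The map $\mathcal A(\U):=(n+is+|\U|^2)\U$ satisfies
\begin{equation}\label{eq:monotone}
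\Re\,(\mathcal A(\U)-\mathcal A(\U'))\cdot\overline{(\U-\U')}\gtrsim(1+|\U|^2+|\U'|^2)|\U-\U'|^2 .
\end{equation}
By the Browder--Minty theorem, for $v\in\mathcal X$ and $t\in[0,1]$ there is a unique $\U=v+\nabla\phi$, with $\phi\in W^{1,4}(\mathbb T)$, such that $\div(\mathcal A(\U)+t\jj)=0$. By \eqref{eq:monotone}, the map $(t,v)\mapsto\U\in L^4$ is continuous and bounded on bounded sets.

Let $\Delta_z$ be the difference operator with step $z\in\R^3$. Apply it to the last equation and test with $\Delta_z\bar\phi$. Using \eqref{eq:monotone} and Young's inequality, we find
$$
\int|\Delta_z\U|^2\lesssim\int(1+|\U|^2+|\U(\cdot+z)|^2)|\Delta_zv|^2+|z|^2\big(\|\U\|_{L^2}^2+\|\nabla\jj\|_{L^2}^2\big).
$$
Since $\|\Delta_zv\|_{L^4}\le|z|\|\nabla v\|_{L^4}$, the field $\U$ stays bounded in $H^1\subset L^6$ when $v$ stays bounded in $\mathcal X$. Therefore
$$
\mathcal K_t(v):=(1-\Delta)^{-1}\big(v+\mathcal A(\U)+t\jj\big)
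$$
maps bounded subsets of $[0,1]\times\mathcal X$ to bounded sets of divergence-free fields in $H^2$, and these are precompact in $\mathcal X$. The map is continuous into $W^{2,4/3}$, hence also into $\mathcal X$.

If $v=\mathcal K_t(v)$, then $\curl(\curl\U)=-\Delta v=\mathcal A(\U)+t\jj$. Since $v$ is the divergence-free part of $\U$, the a priori bound shows that the fixed points are bounded in $\mathcal X$. The map $\mathcal K_0$ is odd, so by Borsuk's theorem the Leray--Schauder degree of $\mathrm{id}-\mathcal K_0$ on a large ball is odd. Hence $\mathcal K_1$ has a fixed point.

{\em Passage to $\R^3$.} Let the period tend to infinity. A subsequence of the periodic solutions converges weakly in $H^1_{\rm loc}$, and strongly in $L^4_{\rm loc}$, to a solution in $H^1(\R^3)$.
\end{proof}

\section{Asymptotic analysis}

We first show that small power excludes filaments. For a constant $n\in[\Lambda^{-1},\Lambda]$ and $0<\delta<1$, let $\mathcal R_\delta:=(-\Delta-n-i\delta)^{-1}$ on $\R^3$. We use two known estimates, both uniform in $\delta$:
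\begin{equation}\label{eq:res}
\|\mathcal R_\delta f\|_{L^4}\lesssim\|f\|_{L^{4/3}},\qquad\|\mathcal R_\delta f\|_{L^4}\lesssim r^{1/2}\|f\|_{L^2}\quad\text{if }\operatorname{supp}f\subset B(x,r),\ r\ge1 .
\end{equation}
The first is due to Kenig, Ruiz and Sogge \cite{KRS}. The second is the dual of an estimate of Ruiz and Vega \cite{RV}; see also \cite{Gut}.

\begin{Lem}\label{lem:L4}
There is $\cP_0=\cP_0(\Lambda)\in(0,1)$ such that, if $n$ is constant, $R\ge4$, and $\U$ solves \eqref{eq:resc} in $B_{2R}$ with $\cP\le\cP_0$, then $\|\U\|_{L^4(B_{R/8})}\lesssim\cP^{1/2}$.
\end{Lem}

\begin{proof}
Let $r\ge1$ and $B(x,2r)\subset B_R$. By Theorem \ref{thm:1} and Lemma \ref{lem:local}(i), $|\U|+|\Hf|\lesssim\cP^{1/2}$ in $B_R$ and $\|\U\|^2_{H^1(B(x,3r/2))}\lesssim\cP r$. Let $\chi$ be a standard cut-off for $B(x,r)$ in $B(x,3r/2)$. Then $Z:=\chi\U$ satisfies
$$
\curl(\curl Z)-nZ=\chi|\U|^2\U+F+\curl(\nabla\chi\times\U),\qquad F:=\chi\I+\nabla\chi\times\Hf .
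$$
The last two terms are $O((\cP/r)^{1/2})$ in $L^2$, and $\|F\|_{L^4}\lesssim\cP^{1/2}$.

Let $\Pi$ be the projection onto divergence-free fields. It is bounded on $L^4$ and commutes with $\mathcal R_\delta$. We have $n(1-\Pi)Z=-(1-\Pi)(\chi|\U|^2\U+F)$. Also $\Pi Z\in H^2$ is the $L^2$ limit, as $\delta\to0$, of $\Pi\mathcal R_\delta$ applied to the right-hand side. So \eqref{eq:res} gives
$$
\|\U\|_{L^4(B(x,r))}\lesssim\cP^{1/2}+\cP\|\U\|_{L^4(B(x,2r))}+\|\U\|^3_{L^4(B(x,2r))}.
$$
Let $N(r)$ be the supremum of $\|\U\|_{L^4(B(x,r))}$ over all $x$ with $B(x,4r)\subset B_R$. Then $N(1)\le C\cP^{1/2}$. Covering $B(x,4r)$ by balls of radius $r$ centred in it, we get $N(2r)\le C(\cP^{1/2}+\cP N(r)+N(r)^3)$. For small $\cP$, induction gives $N(2^k)\le2C\cP^{1/2}$ as long as $2^{k+2}\le R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Pass to a subsequence such that the measures converge, and such that $\|\U_k\|_{L^\infty(B)}$ converges for every ball $B\subset B_1$ with rational centre and radius. Then $\limsup$ may be replaced by $\liminf$ in the definition of $A$.

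If $B(x,2r)\subset B_1$, then $\U_k(x+r\,\cdot)$ solves a problem of the form \eqref{eq:main} in $B_2$. The new parameter is $\eps_k/r$, and (V) holds with the same $\Lambda$. The new power satisfies
\begin{equation}\label{eq:zoom}
\cP_k(x,r)\le\frac1{\eps_k^2r}\int_{B(x,2r)}e_{\eps_k}(\U_k)+r\cP\lesssim\cP(1+\cP)^\kappa,
\end{equation}
where the last step is Theorem \ref{thm:1}.

(a) In the variables of \eqref{eq:resc}, $\int_{B_{1/\eps_k}}g_0\lesssim\cP$. When we return to the original variables and let $k\to\infty$, the divergence term and the last term in \eqref{eq:trace} disappear, and so does the last term in \eqref{eq:force}. The other two terms on the right of \eqref{eq:force} give measures of mass $O(\cP)$. This proves all assertions of (a) except positivity.

Let $0\le\vp\in C_0^\infty(B_1)$. For small $r$ write $\vp=\sum_i\vp_i$, where $0\le\vp_i\in C_0^\infty(B(x_i,r/3))$ and the finitely many balls $B(x_i,2r)\subset B_1$ have bounded overlap. Apply Lemma \ref{lem:adm} around $x_i/\eps_k$ with $R=r/\eps_k$, and then Theorem \ref{thm:abs}(b) with $L=R/3$. By \eqref{eq:zoom}, $\Theta$ can be chosen independently of $k$. The mollification by $\eta$ does not affect the limit, so
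$$
\eps_k^{-2}\int\vp_iT_0(\U_k)\,dx\ge-\Big(Cr\|\vp\|_{L^\infty}\int_{B(x_i/\eps_k,\,r/\eps_k)}g_0+o(1)\Big)\Id .
$$
Summing over $i$ and letting $k\to\infty$, we get $\int\vp\,d\cT\ge-Cr\|\vp\|_{L^\infty}\cP\,\Id$. Since $r$ is arbitrary, $\cT\ge0$.

(b) Theorem \ref{thm:1}, applied to $\U_k(x+r\,\cdot)$, and \eqref{eq:zoom} give
$$
A(x)^2\le C(\Lambda,\cP)\liminf_{r\to0}\frac{\mu(B(x,r))}r .
$$
By the standard density theorem, any Borel set $S$ on which this lower limit is at least $\theta$ satisfies
\begin{equation}\label{eq:dens}
\mathcal H^1(S)\lesssim\mu(S)/\theta .
\end{equation}
As $\mu(B_1)\le\cP$, this bounds $\mathcal H^1(\{A\ge\lambda\})$.

By (a), the spectral decomposition of $\cT$ defines a one-dimensional varifold with weight $\tr\cT$ and first variation $-\div\cT$. Allard's theorem \cite[5.5]{Allard} states that a varifold whose first variation is a Radon measure is rectifiable on the set where its upper density is positive. This set contains $\Sigma$. Hence countably many Lipschitz curves cover $\Sigma$ up to a $\mu$-null set, which is $\mathcal H^1$-null by \eqref{eq:dens}.

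(c) Put $\theta_0:=\cP_0/4$ and suppose that $\liminf_{r\to0}\mu(B(x,r))/r<\theta_0$. Choose a small $r$ with $\mu(B(x,3r))<3\theta_0r$ and $r\cP<\theta_0$. Then $\cP_k(x,r)\le\cP_0$ for large $k$, and Lemma \ref{lem:L4} gives
\begin{equation}\label{eq:finite}
\eps_k^{-3}\int_{B(x,r/8)}|\U_k|^4\,dx\lesssim1 .
\end{equation}
Let $x'\in B(x,r/8)$ and $A(x')\ge\lambda>0$. In the variables of \eqref{eq:resc} we have $\|\jj_k\|_{H^2}\to0$. By \eqref{eq:nehari}, the integral of $e$ over a unit ball is bounded by that of $C(|\U|^2+|\U|^4+|\jj|^2)$ over the doubled ball. Lemma \ref{lem:local}(iii) therefore shows that, for large $k$, any given neighbourhood of $x'$ contributes at least $c(\lambda)>0$ to \eqref{eq:finite}. So $\{A\ge\lambda\}\cap B(x,r/8)$ is finite, and $\Sigma\cap B(x,r/8)$ is countable. Countably many such balls cover all points of lower density less than $\theta_0$. This proves the first assertion of (c), and the second follows from \eqref{eq:dens}.
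\end{proof}

\begin{thebibliography}{99}
\bibitem{AAS} N. Akhmediev, A. Ankiewicz, J.M. Soto-Crespo: {\em Does the nonlinear Schr\"odinger equation correctly describe beam propagation?}, Opt. Lett. 18 (1993), 411--413.
\bibitem{ACP} G. Alberti, M. Cs\"ornyei, D. Preiss: {\em Structure of null sets in the plane and applications}, European Congress of Mathematics, EMS, Z\"urich, 2005, 3--22.
\bibitem{Allard} W.K. Allard: {\em On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem{AZ} Y.M. Assylbekov, T. Zhou: {\em Direct and inverse problems for the nonlinear time-harmonic Maxwell equations in Kerr-type media}, arXiv:1709.07767.
\bibitem{BDPR} T. Bartsch, T. Dohnal, M. Plum, W. Reichel: {\em Ground states of a nonlinear curl-curl problem in cylindrically symmetric media}, NoDEA 23 (2016), Art. 52.
\bibitem{BM} T. Bartsch, J. Mederski: {\em Ground and bound state solutions of semilinear time-harmonic Maxwell equations in a bounded domain}, Arch. Ration. Mech. Anal. 215 (2015), 283--306.
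\bibitem{BFT} G. Baruch, G. Fibich, S. Tsynkov: {\em A high-order numerical method for the nonlinear Helmholtz equation in multidimensional layered media}, J. Comput. Phys. 228 (2009), 3789--3815.
\bibitem{BKM} B. Bieganowski, A. Konysz, J. Mederski: {\em Semiclassical states for the curl-curl problem}, arXiv preprint, December 2023.
\bibitem{CEW} H. Chen, G. Ev\'equoz, T. Weth: {\em Complex solutions and stationary scattering for the nonlinear Helmholtz equation}, SIAM J. Math. Anal. 53 (2021), 2349--2372.
\bibitem{DR} G. De Philippis, F. Rindler: {\em On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016), 1017--1039.
\bibitem{FF} M.D. Feit, J.A. Fleck: {\em Beam nonparaxiality, filament formation, and beam breakup in the self-focusing of optical beams}, J. Opt. Soc. Am. B 5 (1988), 633--640.
\bibitem{Fibich} G. Fibich: {\em Small beam nonparaxiality arrests self-focusing of optical beams}, Phys. Rev. Lett. 76 (1996), 4356--4359.
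\bibitem{GR} L. Gennaioli, F. Rindler: {\em Concentration phenomena and the Vanishing Mass Conjecture}, arXiv:2608.20899.
\bibitem{Glassey} R.T. Glassey: {\em On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977), 1794--1797.
\bibitem{Gut} S. Guti\'errez: {\em Non trivial $L^q$ solutions to the Ginzburg--Landau equation}, Math. Ann. 328 (2004), 1--25.
\bibitem{IW} J. Iaia, H. Warchall: {\em Nonradial solutions of a semilinear elliptic equation in two dimensions}, J. Differential Equations 119 (1995), 533--558.
\bibitem{Kelley} P.L. Kelley: {\em Self-focusing of optical beams}, Phys. Rev. Lett. 15 (1965), 1005--1008.
\bibitem{KRS} C.E. Kenig, A. Ruiz, C.D. Sogge: {\em Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987), 329--347.
\bibitem{Lin} F.-H. Lin: {\em Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999), 785--829.
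\bibitem{Mandel} R. Mandel: {\em Uncountably many solutions for nonlinear Helmholtz and curl-curl equations}, Adv. Nonlinear Stud. 19 (2019), 569--593.
\bibitem{Med} J. Mederski: {\em Ground states of time-harmonic semilinear Maxwell equations in $\R^3$ with vanishing permittivity}, Arch. Ration. Mech. Anal. 218 (2015), 825--861.
\bibitem{RV} A. Ruiz, L. Vega: {\em On local regularity of Schr\"odinger equations}, Internat. Math. Res. Notices 1993, no. 1, 13--27.
\bibitem{Sever} M. Sever: {\em An existence theorem for some semilinear elliptic systems}, J. Differential Equations 226 (2006), 572--593.
\bibitem{Weinstein} M.I. Weinstein: {\em Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.
\bibitem{WZ} H. Wu, J. Zou: {\em Finite element method and its analysis for a nonlinear Helmholtz equation with high wave numbers}, SIAM J. Numer. Anal. 56 (2018), 1338--1359.
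\end{thebibliography}

\end{document}
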